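# Four particles in the plane: classification of the Efimov effect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider four quantum particles in $\mathbb R^2$ with arbitrary masses, bounded short-range interactions and essential spectrum $[0,\infty)$. We determine exactly when there are infinitely many bound states, and we find the leading asymptotics of their number $N(E)$ below $-E$. Either $N(E)$ is bounded, or it is asymptotic to an explicit multiple of $|\ln E|^{1/2}$, $|\ln E|^{1/4}$ or $\ln|\ln E|$. All four possibilities occur. This settles the four-particle case left open by Barth, Bitter and Vugalter, proves the scaling law predicted by Nishida, and shows that pair forces alone can produce a four-body Efimov effect.

## 1. Introduction

### 1.1 Setting

Let $m_1,\dots,m_4>0$ and $m=\sum m_i$. The configuration space is
$$X=\Big\{(r_1,\dots,r_4)\in(\mathbb R^2)^4:\ \sum m_ir_i=0\Big\}\cong\mathbb R^6,\qquad |x|^2=\sum m_i|r_i|^2 .$$
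For $C\subset\{1,2,3,4\}$ with $|C|\ge2$, let $x_C$ be the orthogonal projection of $x$ onto $X^C=\{x\in X: r_i=0\text{ for }i\notin C\}$. The letters $p,q$ denote pairs and $\alpha,\beta$ denote triples, so $X^p\cong\mathbb R^2$ and $X^\alpha\cong\mathbb R^4$. Put
$$H=-\Delta+\sum_C V_C(x_C)\ \text{ on }L^2(X),\qquad h_C=-\Delta+\sum_{C'\subset C}V_{C'}\ \text{ on }L^2(X^C).$$

**Standing assumptions.** The $V_C$ are real and measurable, $|V_C(\xi)|\le \mathrm{const}\,(1+|\xi|)^{-2-\delta}$ for some $\delta>0$, and $h_\alpha\ge0$ for all triples.

By the HVZ theorem, the last condition means $\sigma_{\rm ess}(H)=[0,\infty)$, and it implies $h_p\ge0$. No sign or symmetry is assumed, and any $V_C$ may vanish. Let $N(E)$ be the number of eigenvalues of $H$ below $-E<0$.

### 1.2 Previous results

Barth, Bitter and Vugalter [1] proved that, for $N$ planar particles with pair forces, virtual levels of the $(N-1)$-particle subsystems do not produce infinitely many bound states, **except possibly when $N=4$**. This case is recorded as open in [2].

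Nishida [3] predicted that four bosons at a three-body resonance have bound states with $\ln|E_n|\sim-2\pi^2n^2/27$ if the two-body scattering length is infinite, and that the effect disappears otherwise. Horinouchi [4] extended the prediction to some unequal masses.

Rau and Schulz [5] proved that there are infinitely many bound states for identical particles with resonant three-body forces and no pair forces. They do not obtain the counting asymptotics and do not treat pair forces. Both [1] and [5] allow local singularities, whereas our potentials are bounded.

### 1.3 New results

A nonnegative Schrödinger operator $h$ is *subcritical* if $h\ge W$ for some continuous $W\ge0$, $W\not\equiv0$. Otherwise it is *critical*. Put $s_p=0$ if $h_p$ is critical (for example if $V_p=0$), and $s_p=1$ otherwise. Define
$$k_\alpha=\sum_{p\subset\alpha}s_p,\qquad \mathcal R=\{\alpha: h_\alpha\text{ is critical}\},\qquad \mathcal R_j=\{\alpha\in\mathcal R:k_\alpha=j\}.$$

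Let $f_p$ be the positive solution of $h_pf_p=0$ with $f_p(\xi)\sim(\ln|\xi|)^{s_p}$ at infinity, and let $J_\alpha=\prod_{p\subset\alpha}f_p$. We prove in Section 3 that for $\alpha\in\mathcal R$ there is a unique positive solution of $h_\alpha\varphi_\alpha=0$ with
$$\varphi_\alpha(y)\sim J_\alpha(y)\,|y|^{-2}(\ln|y|)^{-2k_\alpha}\qquad(|y|\to\infty).$$
In particular, $\varphi_\alpha\in L^2$ if and only if $k_\alpha\ge1$. We write $\|\cdot\|$ for the $L^2$ norm.

If $\alpha$ omits particle $i$ and $\beta$ omits $j\ne i$, set
$$\Gamma_{\alpha\beta}=\Big(1-\frac{m_im_j}{(m-m_i)(m-m_j)}\Big)^{-1},\qquad \Gamma_{\alpha\alpha}=0 .$$

**Theorem 1.** Let $L=|\ln E|$ and $E\downarrow0$. Exactly one of the following cases applies.

**(a)** If $|\mathcal R_0|\ge2$, then
$$N(E)=\frac2\pi\sum_{\Lambda>0}\sqrt\Lambda\;L^{1/2}+O(L^{1/4}),$$
where $\Lambda$ runs over the eigenvalues of $(\Gamma_{\alpha\beta})_{\alpha,\beta\in\mathcal R_0}$. At least one of them is positive.

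**(b)** If $\mathcal R_0=\{\alpha\}$ and $\mathcal R_1\ne\emptyset$, then
$$N(E)=\frac4\pi\Big(4\pi^2\sum_{\beta\in\mathcal R_1}\frac{\Gamma_{\alpha\beta}^2}{\|\varphi_\beta\|^2}\Big)^{1/4}L^{1/4}+O(\ln L).$$

**(c)** If $\mathcal R_0=\emptyset$, then
$$N(E)=\frac1\pi\sum_{\Lambda>1/4}\sqrt{\Lambda-\tfrac14}\;\ln L+O(1),$$
where $\Lambda$ runs over the eigenvalues of $\big(4\pi^2\Gamma_{\alpha\beta}/(\|\varphi_\alpha\|\|\varphi_\beta\|)\big)_{\alpha,\beta\in\mathcal R_1}$. The discrete spectrum is finite exactly when the sum is empty.

**(d)** If $|\mathcal R_0|=1$ and $\mathcal R_1=\emptyset$, the discrete spectrum is finite.

**Corollary 2.**

(i) If all pairs are subcritical, the discrete spectrum is finite, even if the triples have virtual levels. This applies when $V_p\not\equiv0$ and $h_p+\varepsilon\Delta\ge0$ for all $p$ and some $\varepsilon>0$.

(ii) Four identical bosons have infinitely many bound states if and only if both $h_p$ and $h_\alpha$ are critical. In that case the bosonic eigenvalues satisfy $\ln|E_n|\sim-2\pi^2n^2/27$.

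**Theorem 3.** Cases (a) and (b) occur with smooth, radial, compactly supported pair potentials and no other forces. Case (a) occurs in this way for identical bosons. With three-body forces, case (c) with $|\mathcal R_1|=2$ occurs with both finite and infinite discrete spectrum.

The law in (b), $\ln|E_n|\sim-cn^4$, lies outside the three universality classes listed in [3]. In (c) there can be infinitely many bound states although every three-body threshold state is an $L^2$ eigenfunction. The constant in (a) agrees with the predictions [4, (18), (34)].

### 1.4 Method and conventions

We use the key idea of Hundertmark, Schulz and Vugalter [2], developed for three particles confined to lines. They separate off the rotation-invariant part of the wave function and apply the conical localization of [6] only to the remainder. The localization error is then harmless because the relevant zero-energy function has a vanishing fraction of its mass in the conical layer.

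Here we separate off one rotation-invariant channel for each critical triple, and this argument shows that the remainder has positive energy (Section 5). The separated channels form a one-dimensional system whose eigenvalues we count. Trial states built from zero-energy solutions go back to [7, 8].

All functions are real. We write $\langle\xi\rangle=1+|\xi|$ and $\ell(\xi)=\ln(e+|\xi|)$, and often use
$$\ell(r')/\ell(r)\lesssim_a(\langle r'\rangle/\langle r\rangle)^a\qquad(0\le r\le r',\ a>0).\tag{1}$$
Let $Q$ be the form of $H$. For positive $\Psi\in C^1\cap H^2_{\rm loc}$ and $v\in C^1_c$,
$$Q[\Psi v]=\int\Psi^2|\nabla v|^2+\int(\Psi H\Psi)v^2,\tag{2}$$
and likewise for $h_C$.

Besides textbook elliptic and Sturm–Liouville theory, we use the following theorem of Fabes, Kenig and Serapioni [9]. *If $a\asymp\mu$ on a ball $2B\subset\mathbb R^n$, where $\mu$ is a Muckenhoupt $A_2$ weight, then nonnegative weak solutions of $\operatorname{div}(a\nabla u)=0$ in $2B$ satisfy $\sup_Bu\le C\inf_Bu$. The constant depends only on $n$, the $A_2$ constant and the comparison constants.*

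## 2. Pairs and Hardy inequalities

The first lemma is classical; compare [10].

**Lemma 4.** After decreasing $\delta\in(0,1)$, the equation $h_pf=0$ has a unique positive $C^1$ solution with
$$f_p=s_p\ln|\xi|+c_p+O(|\xi|^{-\delta}),\qquad\nabla f_p=s_p\,\xi/|\xi|^2+O(|\xi|^{-1-\delta}),$$
where $c_p$ is a constant and $c_p=1$ if $s_p=0$.

*Proof.* A positive solution $f$ exists by the Allegretto–Piepenbrink theorem. By Harnack's inequality on annuli, $f$ is comparable to its circular mean $\bar f(\tau)$, where $\tau=\ln|\xi|$. Hence $\bar f''=O(e^{-\delta\tau})\bar f$. Such an equation has a fundamental system asymptotic to $1$ and $\tau$. Thus $f\lesssim\ell$, and $\bar f$ does not tend to $0$.

By Liouville's theorem, $f-\frac1{2\pi}\ln|\cdot|*(V_pf)$ is constant. This gives the expansions with some coefficient $a\ge0$ in place of $s_p$.

If $a=0$, logarithmic cutoffs $v$ make $\int f^2|\nabla v|^2$ arbitrarily small, so $h_p$ is critical. If $a>0$, then $\int_1^\infty dr/(rf^2)\lesssim1$ on each ray. So $v^2\lesssim\int_1^\infty f^2|\partial_rv|^2r\,dr$ on that ray for $r\ge1$, and $h_p$ is subcritical. Uniqueness follows from the maximum principle for the quotient of two normalized solutions. ∎

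Thus $f_p\asymp\ell^{s_p}$ and $|\nabla\ln f_p|\lesssim g(x_p)$, where $g(\xi)=1/(\langle\xi\rangle\ell(\xi))$.

Let $d\le d'$ be the two smallest of the six numbers $|x_p|$, and put
$$\omega=\langle d\rangle^{-3/2}\langle d'\rangle^{-1/2}.$$
Define $d_\alpha,d_\alpha',\omega_\alpha$ in the same way from the three pairs in $\alpha$. Then $d'_\alpha\asymp|x_\alpha|$ and $\langle x_\alpha\rangle^{-2}\le\omega_\alpha\le\omega$.

Let $J=\prod_pf_p$. Since $X^p\perp X^q$ for disjoint pairs,
$$h_\alpha J_\alpha=U_\alpha J_\alpha,\qquad HJ=\Big(\sum_\alpha U_\alpha+V_{1234}\Big)J,\qquad U_\alpha=V_\alpha-\sum_{\substack{p,q\subset\alpha\\p\ne q}}\nabla\ln f_p\cdot\nabla\ln f_q .\tag{3}$$
By (1),
$$|U_\alpha|\lesssim\ell(x_\alpha)^{-2}\omega_\alpha.\tag{4}$$

**Lemma 5.** Let $v\in C_c^1$.

(i) $\int_X\omega J^2v^2\lesssim\int_XJ^2|\nabla v|^2$, and the same holds on $X^\alpha$ with $\omega_\alpha$ and $J_\alpha$.

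(ii) Let $\varphi\asymp J_\alpha\langle y\rangle^{-2}\ell(y)^{-2k_\alpha}$ on $X^\alpha$, and let $\bar v$ be the mean of $v$ over $|y|<1$. Then $\int\omega_\alpha\varphi^2(v-\bar v)^2\lesssim\int\varphi^2|\nabla v|^2$.

*Proof.* Put $\hat\omega=d^{-3/2}d'^{-1/2}\ge\omega$, using the pairs that belong to the space considered. Suppose a weight $\mu$ and a vector field $Z\in W^{1,1}_{\rm loc}$ satisfy
$$\operatorname{div}(\mu Z)\gtrsim\mu\hat\omega,\qquad |Z|\lesssim(dd')^{-1/2}.$$
Since $|Z|^2\lesssim\hat\omega$, integration by parts and Cauchy–Schwarz give $\int\mu\hat\omega v^2\lesssim\int\mu|\nabla v|^2$.

(i) Let $x_{pq}$ be the projection onto the four-dimensional space $X^p+X^q$, and take
$$Z=\sum_{p\neq q}\big(x_p|x_p|^{-3/2}|x_{pq}|^{-1/2}+x_{pq}|x_{pq}|^{-2}\big).$$
Then $\operatorname{div}Z\ge\frac12\sum|x_p|^{-3/2}|x_{pq}|^{-1/2}\gtrsim\hat\omega$. The weight $\mu_K=\prod_p\ln^{2s_p}(K+|x_p|)$ is comparable to $J^2$, respectively $J_\alpha^2$. It satisfies $|Z\cdot\nabla\ln\mu_K|\lesssim\hat\omega/\ln K$. Fix $K$ large.

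(ii) Take $\mu=|y|^{-4}\mu_K\ln^{-4k_\alpha}(K+|y|)$ and
$$Z=\sum_{p\subset\alpha}x_p|x_p|^{-3/2}|y|^{-1/2}-7y|y|^{-2}.$$
Then $|y|^4\operatorname{div}(|y|^{-4}Z)\ge\frac12\sum|x_p|^{-3/2}|y|^{-1/2}$, and the logarithms are absorbed as before. This proves the inequality for functions with compact support away from $0$.

It extends to functions constant near infinity, because $r^{-2}\int_{r<|y|<2r}\mu\to0$. Apply it to $v-\bar v$ times a cutoff that vanishes for $|y|\le1$ and equals $1$ for $|y|\ge2$. Poincaré's inequality on $|y|<2$ handles the rest. ∎

## 3. Three-body threshold states

In this section $\alpha$ is fixed and dropped from the notation. Write $\rho=|y|$ and $\tau=\ln\rho$.

**Proposition 6.** If $h$ is subcritical, then $h[Jv]\gtrsim\int J^2|\nabla v|^2$. If $h$ is critical, then $h\varphi=0$ has a unique positive solution $\varphi=J\eta$ such that, for large $\rho$,
$$\eta=\rho^{-2}\tau^{-2k}\big(1+O(\tau^{-1})\big),\qquad\nabla\ln\eta=-\frac{2y}{\rho^2}+O\Big(\frac1{\tau\langle d\rangle}\Big).\tag{5}$$
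Moreover,
$$\int UJ\varphi\,dy=-4\pi^2.\tag{6}$$

*Proof.* **Step 1: the alternative.** Let $\mathcal D$ be the completion of $C_c^1$ in the form $D[v]=\int J^2|\nabla v|^2$. We have $h[Jv]=D[v]+\int UJ^2v^2$. The last form is compact on $\mathcal D$, by (4), Lemma 5(i) and Rellich's theorem.

So either $h[Jv]\gtrsim D[v]$, or the form has a nonzero null vector $\eta\in\mathcal D$. In the first case $h$ is subcritical by Lemma 5(i). In the second, $|\eta|$ is also a null vector, so by Harnack's inequality we may take $\eta>0$. Then $h$ is critical, $\eta\in C^1$, and
$$\mathcal L\eta=0,\qquad\mathcal L=-\Delta-2\nabla\ln J\cdot\nabla+U.$$

For large $r$, the form is at least $D/2$ on elements of $\mathcal D$ vanishing in $\rho\le r$. Hence the Dirichlet problem for $\mathcal L$ in $\rho>r$ is solvable among restrictions of elements of $\mathcal D$. The comparison principle holds in the same class, as one sees by testing with the positive part of a difference.

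**Step 2: barriers.** For $s_p=1$, Lemma 4 gives
$$|x_p\cdot\nabla\ln f_p-\tau^{-1}|\lesssim\langle x_p\rangle^{-\delta}+\frac{\ell(\rho/\langle x_p\rangle)}{\tau\,\ell(x_p)}.$$
For $s_p=0$ it gives $|x_p\cdot\nabla\ln f_p|\lesssim\langle x_p\rangle^{-\delta}$. By (1), therefore, $y\cdot\nabla\ln J=k/\tau+O(\tau^{-2}\rho^2\omega)$. It follows that
$$\mathcal L(\rho^{-2}\tau^{-j})=\rho^{-2}\tau^{-j}\Big(\frac{4k-2j}{\rho^2\tau}+O(\tau^{-2}\omega)\Big).$$
With $\eta_0=\rho^{-2}\tau^{-2k}$, this gives
$$\mathcal L\eta_0=O(\eta_0\tau^{-2}\omega),\qquad\mathcal L(\eta_0/\tau)=\eta_0\tau^{-2}\big(-2\rho^{-2}+O(\omega/\tau)\big).\tag{7}$$

There is a Lipschitz function $b_p$ on $X^p$ such that, weakly,
$$f_p^{-2}\operatorname{div}(f_p^2\nabla b_p)\gtrsim\langle\xi\rangle^{-3/2},\qquad|b_p|\lesssim\langle\xi\rangle^{1/2},\qquad|\nabla b_p|\lesssim\langle\xi\rangle^{-1/2}.$$
To construct it, solve $f_p^{-2}\operatorname{div}(f_p^2\nabla b_p)=1$ in a large disc $|\xi|<r_1$ with zero boundary values. Continue by $K(|\xi|^{1/2}-r_1^{1/2})$ outside, with $K$ so large that the radial derivative jumps upward.

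Let $G=\eta_0\tau^{-2}\rho^{-1/2}$. Then
$$\mathcal L(Gb_p)=-Gf_p^{-2}\operatorname{div}(f_p^2\nabla b_p)+b_p\mathcal LG-2\nabla G\cdot\nabla b_p-2G\sum_{q\ne p}\nabla\ln f_q\cdot\nabla b_p.$$
Here $|\mathcal LG|\lesssim(\rho^{-2}+\tau^{-2}\omega)G$. Since $G$ is radial, $|\nabla G\cdot\nabla b_p|\lesssim G\rho^{-3/2}$. One of $|x_p|,|x_q|$ is comparable to $\rho$, so (1) gives $g(x_q)\langle x_p\rangle^{-1/2}\lesssim\tau^{-1}\langle d\rangle^{-3/2}$. Thus, for large $\rho$,
$$\mathcal L\Big(G\sum_pb_p\Big)\le\eta_0\tau^{-2}(-c\,\omega+C\rho^{-2}).$$

Put $\eta_\pm=\eta_0\pm K_2\big(K_1\eta_0/\tau+G\sum_pb_p\big)$, choosing first $K_1$ and then $K_2$ large. By (7), for large $\rho$,
$$\mathcal L\eta_+\le0\le\mathcal L\eta_-,\qquad\eta_\pm=\eta_0(1+O(1/\tau)).$$
Both functions belong to the class of Step 1, since $J^2(|\nabla\eta_\pm|^2+\rho^{-2}\eta_\pm^2)$ is integrable at infinity.

**Step 3: asymptotics.** Comparison gives $\eta\asymp\eta_0$. Let $\eta^r$ solve $\mathcal L\eta^r=0$ in $\rho>r$ with boundary values $\eta_0$. Comparison also gives
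$$\eta^r=\eta_0\,(1+O(1/\ln r))\qquad\text{uniformly in }\rho\ge r.$$

The quotient $\sigma=\eta^r/\eta$ is uniformly bounded and solves $\operatorname{div}(J^2\eta^2\nabla\sigma)=0$. By comparison with multiples of $\eta$, its oscillation $o(s)$ over $\rho\ge s$ equals its oscillation over $\rho=s$, for $s\ge r$.

The weight $J^2$ is in $A_2$. Indeed, for each real $a$, the mean of $\ell(x_p)^a$ over a ball with centre $x^0$ and radius $s$ is comparable to $\ell(|x_p^0|+s)^a$, and Hölder's inequality handles the product.

On $s<\rho<4s$ the function $\eta$ is comparable to a constant. Apply [9] to $\sup_{\rho\ge s}\sigma-\sigma$ and $\sigma-\inf_{\rho\ge s}\sigma$ along the sphere $\rho=2s$. This gives $o(2s)\le\theta\,o(s)$ with a fixed $\theta<1$. Hence $o(r^2)\lesssim r^{-c}$, and the oscillation of $\eta_0/\eta$ over $\rho\ge r^2$ is $O(1/\ln r)$. After normalizing $\eta$, this is the first part of (5). Uniqueness follows as in Lemma 4.

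The function $e=\eta/\eta_0-1=O(1/\tau)$ satisfies
$$-\Delta e-2\nabla\ln(J\eta_0)\cdot\nabla e=O(\tau^{-2}\langle d\rangle^{-2}).$$
The drift is $O(1/\langle d\rangle)$. The interior gradient estimate on a ball of radius $\langle d\rangle/4$ gives $|\nabla e|\lesssim1/(\tau\langle d\rangle)$. This completes (5).

**Step 4: the flux.** From now on $0\le\chi\le1$ is a fixed smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The equation gives
$$\int UJ^2\eta\,\chi(\rho/n)=-\int J^2\nabla\eta\cdot\nabla\chi(\rho/n).$$
The ratio $J^2/\tau^{2k}$ is bounded and tends to $1$ in almost every direction. By (5), the right side tends to $-2|S^3|=-4\pi^2$. The left side converges by (4). ∎

For $\alpha\in\mathcal R$ define
$$M_\alpha(t)=\begin{cases}2\pi^2t,&k_\alpha=0,\\ \|\varphi_\alpha\|^2,&k_\alpha\ge1,\end{cases}\qquad a_\alpha(t)=\frac{t^{-k_\alpha}}{\sqrt{M_\alpha(t)}}\lesssim t^{-1/2}.$$
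Proposition 6 and Lemma 4 give
$$\varphi_\alpha\lesssim\langle y\rangle^{-2}\ell(y)^{-k_\alpha},\qquad J_\alpha\varphi_\alpha\lesssim\langle y\rangle^{-2},\qquad|\nabla\varphi_\alpha|\lesssim\varphi_\alpha/\langle d_\alpha\rangle,\tag{8}$$
and, for each fixed $c>0$,
$$\int_{|y|<ce^t}\varphi_\alpha^2=M_\alpha(t)\big(1+O(t^{-1/2})\big).\tag{9}$$
Thus $a_\alpha^2$ measures the fraction of the mass that lies in a layer $|y|\asymp e^t$.

## 4. The channels

Write $R=|x|=e^t$. We work in $t>t_0$ with $t_0$ large; implicit constants do not depend on $t_0$. Define the spherical integral
$$\{F\}(t)=\frac{R^6}{2\pi}\int_{S^5}F(R\theta)\,d\theta,\qquad\text{so that}\qquad\int F\,dx=2\pi\int\{F\}\,dt .$$

Let $K_\alpha$ be the cone $|x_\alpha|<\gamma R$. Fix $\gamma\le\frac12$ so small that $|x_p|\ge2\gamma R$ on $K_\alpha$ whenever $p\not\subset\alpha$. The cones are then disjoint, and $d=d_\alpha$, $d'=d'_\alpha$, $\omega=\omega_\alpha$ on $K_\alpha$.

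On $K_\alpha$ use the coordinates $(y,t,\vartheta)$, where $y=x_\alpha$ and $\vartheta$ is the polar angle of $x-x_\alpha\in\mathbb R^2$. In these coordinates
$$dx=R^2\,dy\,d\vartheta\,dt,\qquad x\cdot\nabla=\partial_t+y\cdot\nabla_y,\qquad|\nabla_yv|^2+R^{-2}|\partial_\vartheta v|^2\lesssim|\nabla v|^2.\tag{10}$$

The means of $\omega_\alpha$ and $\langle d_\alpha\rangle^{-1}$ over $|y|=\rho$ are $O(\langle\rho\rangle^{-2})$ and $O(\langle\rho\rangle^{-1})$. Also $|x_p|^{-3/2}|x_q|^{-1}$ is integrable on $S^5$ for $p\ne q$. With (1) and (8) we obtain
$$\{\omega\,\ell(d')^{-j}\}\lesssim R^4t^{-j}\quad(j=0,1,2),\qquad\int_{|y|<R}\frac{\varphi_\alpha}{\langle d_\alpha\rangle}\,dy\lesssim Rt^{-k_\alpha}.\tag{11}$$

For $\alpha\in\mathcal R$ define
$$\Phi_\alpha=\varphi_\alpha(x_\alpha)\prod_{p\not\subset\alpha}F_p,\qquad F_p=\big(f_p/t^{s_p}\big)^{\chi(|x_p|/(\gamma R))}.$$

**Lemma 7.** Everywhere, $|\nabla\Phi_\alpha|\lesssim\Phi_\alpha/\langle d\rangle$. On $K_\alpha$ we have $\Phi_\alpha=\varphi_\alpha$ and $|H\Phi_\alpha|\lesssim R^{-2-\delta}\Phi_\alpha$. Outside $K_\alpha$,
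$$\Phi_\alpha\lesssim t^{-k_\alpha}R^{-2},\qquad|H\Phi_\alpha|\lesssim\Phi_\alpha\,\omega/\ell(d').\tag{12}$$
For $\beta\in\mathcal R\setminus\{\alpha\}$, in the coordinates of $K_\beta$ and uniformly in $\vartheta$,
$$R^2\int_{|y|<\gamma R}\varphi_\beta H\Phi_\alpha\,dy=-4\pi^2\Gamma_{\alpha\beta}\,t^{-k_\alpha-k_\beta}\big(1+O(t^{-1/2})\big).\tag{13}$$
The same expression with $|H\Phi_\alpha|$ in place of $H\Phi_\alpha$ is $O(t^{-k_\alpha-k_\beta})$.

*Proof.* Let $r_p=\ln(F_p/f_p)$. Lemma 4 and the identity $\Delta\ln f_p=V_p-|\nabla\ln f_p|^2$ give
$$R|\nabla r_p|+R^2|\Delta r_p|\lesssim\begin{cases}t^{-1},&s_p=1,\\R^{-\delta},&s_p=0.\end{cases}\tag{14}$$
Together with (8) and $F_p\lesssim1$, this gives the bounds on $\Phi_\alpha$ and $\nabla\Phi_\alpha$. On $K_\alpha$ every $V_C$ with $C\not\subset\alpha$ is $O(R^{-2-\delta})$, which gives the claim there.

Outside $K_\alpha$, write $\Phi_\alpha=J\eta_\alpha e^r$ with $r=\sum_{p\not\subset\alpha}r_p$. By (3),
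$$\frac{H\Phi_\alpha}{\Phi_\alpha}=\sum_{\beta\ne\alpha}U_\beta+V_{1234}-2\nabla\ln\eta_\alpha\cdot\sum_{p\not\subset\alpha}\nabla\ln f_p-\Delta r-|\nabla r|^2-2\nabla r\cdot\nabla\ln(J\eta_\alpha).$$
The terms containing $r$ are $O(1/(tR\langle d\rangle))$. By (5), the third term is bounded by a constant times $\big(R^{-1}+t^{-1}\langle d_\alpha\rangle^{-1}\big)\sum_{p\not\subset\alpha}g(x_p)$. The pair defining $d_\alpha$ differs from every such $p$. So (1) yields
$$\frac{H\Phi_\alpha}{\Phi_\alpha}=\sum_{\beta\ne\alpha}U_\beta+O(t^{-1}\nu\omega),\qquad\nu=\Big(\frac{\langle d'\rangle}R\Big)^{1/2}+\frac1{\ell(d')}.\tag{15}$$
With (4), this proves (12).

On $K_\beta$, every term of the sum in (15) other than $U_\beta$ can be absorbed in the error. A direct computation gives $|x_\alpha|^2=R^2/\Gamma_{\alpha\beta}$ on the plane $x_\beta=0$. By (5) and Lemma 4, on $K_\beta$,
$$\Phi_\alpha=\Gamma_{\alpha\beta}\,t^{-k_\alpha-k_\beta}R^{-2}J_\beta(y)\big(1+O(t^{-1}+|y|/R)\big).$$
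Now use (6). By (4) and (8), the errors in the integral are bounded by a constant times
$$\int_{\gamma R}^\infty\frac{d\rho}{\rho\,\ell(\rho)^2}+\int_0^R\Big(\frac{t^{-1}+\rho/R}{\ell(\rho)^2}+\frac{(\langle\rho\rangle/R)^{1/2}+\ell(\rho)^{-1}}t\Big)\frac{d\rho}{\langle\rho\rangle}\lesssim\frac{\ln t}t .$$
This proves (13). The last claim follows in the same way, since $U_\beta J_\beta\varphi_\beta\in L^1$. ∎

For $u\in C^1_c((t_0,\infty);\mathbb R^{\mathcal R})$ put
$$Su=\sum_{\alpha\in\mathcal R}\Phi_\alpha u_\alpha(t),\qquad\tilde u_\alpha=\sqrt{M_\alpha}\,u_\alpha,$$
$$A_{\alpha\beta}(t)=4\pi^2\Gamma_{\alpha\beta}a_\alpha a_\beta,\qquad\kappa(t)=\sum_{\alpha\ne\beta}a_\alpha a_\beta\lesssim t^{-1}.$$
With a dot denoting $d/dt$, define the effective form and two error forms:
$$\mathfrak q[u]=\int\Big(\sum_\alpha M_\alpha\dot u_\alpha^2-\tilde u\cdot A\tilde u\Big)dt,$$
$$\mathfrak e[u]=\int\Big(t^{-1/2}\sum_\alpha M_\alpha\dot u_\alpha^2+(t^{-1/2}\kappa+t^{-3})|\tilde u|^2\Big)dt,\qquad\mathfrak e_0[u]=\sum_{\alpha\in\mathcal R_0}\int t^{-2}\tilde u_\alpha^2\,dt .$$

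**Proposition 8.** $\ \mathfrak q[u]-C\mathfrak e[u]\le\frac1{2\pi}Q[Su]\le\mathfrak q[u]+C\mathfrak e[u]+C\mathfrak e_0[u]$.

*Proof.* Integration by parts gives
$$Q(\Phi_\alpha u_\alpha,w)=\int u_\alpha wH\Phi_\alpha+\int\nabla u_\alpha\cdot(\Phi_\alpha\nabla w-w\nabla\Phi_\alpha).\tag{16}$$

*Off-diagonal terms.* Let $\alpha\ne\beta$. Splitting the sphere into $K_\alpha$, $K_\beta$ and the rest, we get from (11) and Lemma 7
$$R^{-2}\{\Phi_\alpha\Phi_\beta\}\lesssim R^{-1}\{\Phi_\alpha\Phi_\beta/\langle d\rangle\}\lesssim t^{-k_\alpha-k_\beta},\tag{17}$$
$$\{\Phi_\beta H\Phi_\alpha\}=-4\pi^2\Gamma_{\alpha\beta}\,t^{-k_\alpha-k_\beta}\big(1+O(t^{-1/2})\big).$$
Take $w=\Phi_\beta u_\beta$ in (16). The first integral equals $-2\pi\int A_{\alpha\beta}\tilde u_\alpha\tilde u_\beta+O(\mathfrak e[u])$. By (17), the second is bounded by
$$C\int\kappa\sqrt{M_\alpha}\,|\dot u_\alpha|\big(\sqrt{M_\beta}\,|\dot u_\beta|+|\tilde u_\beta|\big)dt\lesssim\mathfrak e[u],$$
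where we used $t^{1/2}\kappa^2\lesssim t^{-1/2}\kappa$.

*Diagonal terms.* By (9), (11) and Lemma 7,
$$R^{-2}\{\Phi_\alpha^2\}=M_\alpha\big(1+O(t^{-1/2})\big),\qquad\{\Phi_\alpha H\Phi_\alpha\}=O(t^{-2k_\alpha-1}).\tag{18}$$
With (2), this proves everything except the lower bound when $k_\alpha=0$.

In that case write $\Phi_\alpha=\Phi'F$, where $F=\prod_{s_p=1}F_p$. By (2),
$$Q[\Phi_\alpha u_\alpha]=\int\Phi'^2|\nabla(Fu_\alpha)|^2+\int\frac{H\Phi'}{\Phi'}\,\Phi_\alpha^2u_\alpha^2.$$
Restrict the first integral to $K_\alpha$, where $F=1$. By (9) it is at least $2\pi\int M_\alpha(1-Ct^{-1/2})\dot u_\alpha^2$.

On $K_\alpha$ we have $H\Phi'/\Phi'=O(R^{-2-\delta})$. The function $\Phi'$ contains only critical pair factors. So outside $K_\alpha$, Lemma 4, (8) and (14) give
$$\frac{H\Phi'}{\Phi'}=\sum_{s_p=1}V_p+O\Big(\sum_{p\ne q}\langle x_p\rangle^{-1-\delta}\langle x_q\rangle^{-1}\Big).$$
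The $O$-term contributes $O(R^{-\delta})$ to $\{\Phi_\alpha^2H\Phi'/\Phi'\}$. For $s_p=1$ we have $\Phi_\alpha\lesssim R^{-2}\ell(x_p)/t$ outside $K_\alpha$, and $\{|V_p|\ell(x_p)^2\}\lesssim R^4$. Hence $V_p$ contributes $O(t^{-2})$. The second integral is therefore $O(\int t^{-2}u_\alpha^2)=O(\int t^{-3}\tilde u_\alpha^2)$. ∎

## 5. The remainder has positive energy

Given $\varepsilon>0$, there are $\gamma'\in(0,\gamma)$ and a partition of unity $\xi_0^2+\sum_\alpha\xi_\alpha^2=1$, smooth and homogeneous of degree zero on $X\setminus\{0\}$, with these properties:

- $\xi_\alpha$ is supported in $K_\alpha$ and equals $1$ for $|x_\alpha|\le\gamma'R$;
- $\sum_j|\nabla\xi_j|^2\le\varepsilon|x_\alpha|^{-2}$ in the layer $\gamma'R<|x_\alpha|<\gamma R$.

Indeed, in $K_\alpha$ take $\xi_\alpha$ and $\xi_0$ to be the cosine and sine of a slowly varying function of $\ln(|x_\alpha|/R)$.

For $\alpha\in\mathcal R$ put
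$$\zeta_\alpha=\chi\Big(\frac{2|x_\alpha|}{\gamma'R}\Big),\qquad(\Pi_\alpha w)(t)=\frac1{2\pi}\iint\zeta_\alpha\varphi_\alpha w\,dy\,d\vartheta.$$
Call $w\in C_c^1(t>t_0)$ *transverse* if $\Pi_\alpha w\equiv0$ for all $\alpha\in\mathcal R$.

Let $\Psi_0=J$, let $\Psi_\alpha=\varphi_\alpha$ for $\alpha\in\mathcal R$, and let $\Psi_\alpha=J_\alpha$ for $\alpha\notin\mathcal R$. Write
$$w_j=\xi_jw=\Psi_jv_j,\qquad D_j=\int\Psi_j^2|\nabla v_j|^2\,dx.$$
For $\alpha\in\mathcal R$, let $\bar v_\alpha(t,\vartheta)$ be the mean of $v_\alpha$ over $|y|<1$. Below, "$j\notin\mathcal R$" includes $j=0$.

**Proposition 9.** Fix $\varepsilon$ small and then $t_0$ large. For transverse $w$ we have $\sum_jD_j\lesssim Q[w]$ and $\int R^{-2}w^2\lesssim Q[w]$. Moreover,
$$\int\omega w_j^2\lesssim D_j\quad(j\notin\mathcal R),\qquad\int_{K_\alpha}\omega\varphi_\alpha^2(v_\alpha-\bar v_\alpha)^2\lesssim D_\alpha\quad(\alpha\in\mathcal R),\tag{19}$$
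$$\iint M_\alpha\bar v_\alpha^2\,d\vartheta\,dt\lesssim D_\alpha\quad(\alpha\in\mathcal R).\tag{20}$$

*Proof.* The bounds (19) are Lemma 5, applied on $X$ for $j=0$ and in the variable $y$ otherwise. Their constants do not depend on $\varepsilon$.

For (20), let $\hat v(t,\vartheta)$ be the mean of $v_\alpha$ with respect to $\zeta_\alpha\varphi_\alpha^2\,dy$. By (9), this measure has mass between $M_\alpha/2$ and $2M_\alpha$. Transversality says that $\int\hat v\,d\vartheta=0$. Wirtinger's and Jensen's inequalities give
$$M_\alpha\int\hat v^2\,d\vartheta\lesssim\iint\varphi_\alpha^2|\partial_\vartheta v_\alpha|^2\,dy\,d\vartheta,\qquad M_\alpha(\hat v-\bar v_\alpha)^2\lesssim\int\zeta_\alpha\varphi_\alpha^2(v_\alpha-\bar v_\alpha)^2\,dy.$$
Integrate and use (10), (19) and $R^2\omega\gtrsim1$. This gives (20). It follows that $\int R^{-2}w_j^2\lesssim D_j$ for every $j$.

Next, $Q[w_j]\ge cD_j$ for large $t_0$, with $c$ independent of $\varepsilon$:

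- For $j=0$, use (2), (3) and (19). By (4), $|HJ/J|\le C_{\gamma'}t^{-2}\omega$ on the support of $\xi_0$.
- For a subcritical triple, use Proposition 6. For a critical triple, use (2) with $\varphi_\alpha$. In both cases the remaining potentials are $O(R^{-2-\delta})$ and are absorbed.

The IMS formula reads $Q[w]=\sum_jQ[w_j]-\int\sum_j|\nabla\xi_j|^2w^2$. In the layer of $K_\alpha$ we have $w^2=w_0^2+w_\alpha^2$ and $|y|^{-2}\lesssim\omega$. By (19), the localization error is at most
$$C\varepsilon\sum_jD_j+2\varepsilon\sum_{\alpha\in\mathcal R}\iint\bar v_\alpha^2\Big(\int_{\gamma'R<|y|<\gamma R}\frac{R^2}{|y|^2}\varphi_\alpha^2\,dy\Big)d\vartheta\,dt.$$
By (8), the inner integral is at most $C_{\gamma'}t^{-2k_\alpha}=C_{\gamma'}a_\alpha^2M_\alpha$. By (20), the error is at most $(C\varepsilon+C_{\gamma'}/t_0)\sum_jD_j$, which is absorbed. ∎

From now on $\varepsilon$ and $\gamma'$ are fixed.

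**Proposition 10.** For transverse $w$, $\ |Q(Su,w)|^2\lesssim\mathfrak e[u]\,Q[w]$.

*Proof.* Let $W=\sum_j|w_j|\ge|w|$. For $\beta\in\mathcal R$, write $w_\beta=\varphi_\beta(v_\beta-\bar v_\beta)+\varphi_\beta\bar v_\beta$ on $K_\beta$. Proposition 9 and Cauchy–Schwarz give, for every function $P\ge0$,
$$\Big(\int PW\Big)^2\lesssim Q[w]\Big[\int\frac{P^2}\omega\,dx+\sum_{\beta\in\mathcal R}\iint\frac1{M_\beta}\Big(R^2\int_{|y|<\gamma R}P\varphi_\beta\,dy\Big)^2d\vartheta\,dt\Big].\tag{21}$$
Fix $\alpha\in\mathcal R$, write $k=k_\alpha$, and split (16) into three parts.

*The term $\int u_\alpha wH\Phi_\alpha$.* By Lemma 7, the square of the part over $K_\alpha$ is $\lesssim\int R^{-2}w^2\,dx\cdot\int R^{-2\delta}\tilde u_\alpha^2\,dt\lesssim Q[w]\,\mathfrak e[u]$.

For the rest, apply (21) with $P=|u_\alpha H\Phi_\alpha|$ outside $K_\alpha$ and $P=0$ inside. By (11) and Lemma 7, the bracket is
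$$\lesssim\int a_\alpha^2\Big(t^{-2}+\sum_{\beta\ne\alpha}a_\beta^2\Big)\tilde u_\alpha^2\,dt\lesssim\int(t^{-3}+\kappa^2)\tilde u_\alpha^2\,dt\lesssim\mathfrak e[u].$$

*The gradient term with the factor $1-\zeta_\alpha$.* Here $|x_\alpha|\gtrsim R$, so $\Phi_\alpha\lesssim t^{-k}R^{-2}$. Since $w=\sum\xi_jw_j$ and $|\nabla\ln\Psi_j|\lesssim1/\langle d\rangle$, the integrand is
$$\lesssim|\dot u_\alpha|\,t^{-k}R^{-3}\Big(\sum_j\Psi_j|\nabla v_j|+\frac W{\langle d\rangle}\Big).$$
Use Cauchy–Schwarz for the sum. For the other term use (21) with $P=|\dot u_\alpha|t^{-k}R^{-3}/\langle d\rangle$, together with $\langle d\rangle^{-2}/\omega\lesssim R^2\omega$ and (11). In both cases the square of the integral is $\lesssim Q[w]\int t^{-2k}\dot u_\alpha^2\,dt$.

*The gradient term with the factor $\zeta_\alpha$.* Here $\Phi_\alpha=\varphi_\alpha$ and $w=\varphi_\alpha v_\alpha$. By (10), this term equals
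$$\iiint\dot u_\alpha\,\zeta_\alpha\varphi_\alpha^2\,(\partial_tv_\alpha+y\cdot\nabla_yv_\alpha)\,dy\,d\vartheta\,dt.$$
Differentiating $\Pi_\alpha w=0$ in $t$ lets us replace $\zeta_\alpha\partial_tv_\alpha$ by $-(\partial_t\zeta_\alpha)v_\alpha$. By (8),
$$\int(\partial_t\zeta_\alpha)^2\varphi_\alpha^2\,dy+R^{-2}\int_{|y|<R}|y|^2\varphi_\alpha^2\,dy\lesssim t^{-2k}.$$
Cauchy–Schwarz and Proposition 9 again bound the square by $CQ[w]\int t^{-2k}\dot u_\alpha^2\,dt$.

Finally, $t^{-2k}\lesssim M_\alpha/t$, so $\int t^{-2k}\dot u_\alpha^2\,dt\lesssim\mathfrak e[u]$. ∎

## 6. Proof of Theorem 1

For a sufficiently large constant $C$, put
$$\mathfrak q_-=\mathfrak q-C\mathfrak e,\qquad\mathfrak q_+=\mathfrak q+C\mathfrak e+C\mathfrak e_0,$$
and increase $t_0$ so that $Ct_0^{-1/2}\le\frac12$. Let $n_\pm(T)$ be the index of $\mathfrak q_\pm$ on $H_0^1((t_0,T);\mathbb R^{\mathcal R})$, that is, the largest dimension of a negative subspace. We first show that
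$$n_+(T-2\ln T)\le N(E)\le n_-(T)+O(1),\qquad T=L/2.\tag{22}$$

**Decomposition.** By (9) and (17), the matrix $(M_\alpha M_\beta)^{-1/2}\Pi_\alpha\Phi_\beta$ tends to the identity as $t\to\infty$. So every $\psi\in C_c^1(t>t_0)$ can be written uniquely as $\psi=Su+w$ with $w$ transverse. Since $|\Pi_\alpha\psi|^2\lesssim M_\alpha R^{-2}\{\psi^2\}$, and by (18),
$$R^{-2}\{(Su)^2\}\lesssim|\tilde u|^2\lesssim R^{-2}\{\psi^2\}.\tag{23}$$
Propositions 8 and 10 give
$$Q[\psi]\ge2\pi\,\mathfrak q_-[u]+\tfrac12Q[w].\tag{24}$$

**Lower bound in (22).** Let $u$ be supported in $t<T-2\ln T$. By (23),
$$E\|Su\|^2\lesssim\int e^{2(t-T)}|\tilde u|^2\le\int t^{-4}|\tilde u|^2.$$
So $Q[Su]+E\|Su\|^2\le2\pi\,\mathfrak q_+[u]$. Since $S$ is injective, the min–max principle applies.

**Upper bound in (22).** Given $\varepsilon'>0$, choose smooth functions of $t$ with $\theta_0^2+\theta_1^2=1$ and $\dot\theta_0^2+\dot\theta_1^2\le\varepsilon'$, such that $\theta_1=0$ for $t\le t_0+1$ and $\theta_1=1$ beyond some $t_1$. For $\psi\in C_c^\infty(X)$ put $\psi_i=\theta_i\psi$. The IMS formula gives
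$$Q[\psi]+E\|\psi\|^2\ge\big(Q[\psi_0]-\|\psi_0\|^2\big)+\Big(Q[\psi_1]+E\|\psi_1\|^2-\varepsilon'\int_{t<t_1}R^{-2}\psi_1^2\Big).$$
The first bracket is a Dirichlet form on a fixed ball, so its index is finite and independent of $E$.

Write $\psi_1=Su+w$ and fix $\varepsilon'$ small. By (23), (24) and Proposition 9, the second bracket is at least
$$2\pi\,\mathfrak q_-[u]-C\int_{t_0}^{t_1}|\tilde u|^2+c\int e^{2(t-T)}|\tilde u|^2.$$
Imposing $u(t_1)=u(T)=0$ changes the index by at most $8$. The interval $(t_0,t_1)$ contributes a bounded index. On $(T,\infty)$ the integrand is nonnegative for large $T$. This proves (22).

**Case (d).** Here $\kappa\lesssim t^{-5/2}$. Cauchy–Schwarz and $u(t_0)=0$ give $|\tilde u(t)|^2\lesssim t\ln t\int\sum M_\alpha\dot u_\alpha^2$. Since $t^{-3/2}\ln t$ is integrable at infinity, $\mathfrak q_-\ge0$ for large $t_0$. Hence $N(E)=O(1)$.

**Cases (a), (b), (c).** Put $b=1,\frac32,2$ respectively. Then $\kappa\lesssim t^{-b}$ and $A(t)=t^{-b}A^0+O(t^{-b-1/2})$. The nonzero entries of the symmetric matrix $A^0$ are as follows.

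| Case | Indices | $A^0_{\alpha\beta}$ |
|---|---|---|
| (a) | $\alpha,\beta\in\mathcal R_0$ | $2\Gamma_{\alpha\beta}$ |
| (b) | $\alpha\in\mathcal R_0,\ \beta\in\mathcal R_1$ | $2\sqrt2\,\pi\,\Gamma_{\alpha\beta}/\lVert\varphi_\beta\rVert$ |
| (c) | $\alpha,\beta\in\mathcal R_1$ | $4\pi^2\Gamma_{\alpha\beta}/(\lVert\varphi_\alpha\rVert\lVert\varphi_\beta\rVert)$ |

For $\alpha\in\mathcal R_0$ we have $M_\alpha\dot u_\alpha^2=(\dot{\tilde u}_\alpha-\tilde u_\alpha/(2t))^2$. After an integration by parts, this may be replaced in $\mathfrak q_\pm$ by $\dot{\tilde u}_\alpha^2+O(t^{-2})\tilde u_\alpha^2$. This error and $\mathfrak e_0$ occur only in (a) and (b), where $t^{-2}\le t^{-b-1/2}$.

Now substitute $d\tau=dt/(1\pm Ct^{-1/2})$, so that $\tau=t+O(t^{1/2})$, and diagonalize $A^0$. The forms $\mathfrak q_\pm$ then lie between direct sums, over the eigenvalues $\lambda$ of $A^0$, of the scalar forms
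$$\int\big(v'^2-Pv^2\big)\,d\tau,\qquad P=\lambda\tau^{-b}\pm C'\tau^{-b-1/2}.$$
On both sides of (22) the interval ends at $T+O(T^{1/2})$. By Sturm's theorem, each scalar index equals, up to $O(1)$, the number of zeros of a solution of $v''+Pv=0$.

*Let $b<2$ and $\lambda>0$.* For large $\tau$ the modified Prüfer angle satisfies $\theta'=\sqrt P+\frac{P'}{4P}\sin2\theta$. The number of zeros is therefore
$$\frac{\sqrt\lambda}{\pi(1-b/2)}\,T^{1-b/2}+O(\ln T).$$

*Let $b<2$ and $\lambda\le0$.* Comparison with $P=C'\tau^{-b-1/2}$ gives $O(T^{1/4})$ zeros if $b=1$, and $O(\ln T)$ zeros if $b=\frac32$.

In (a), $A^0$ is nonzero and traceless, so it has a positive eigenvalue. In (b), its only positive eigenvalue is $\big(8\pi^2\sum_\beta\Gamma_{\alpha\beta}^2/\|\varphi_\beta\|^2\big)^{1/2}$. Setting $T=L/2$ proves (a) and (b).

*Let $b=2$.* The substitution $\tau=e^s$, $v=e^{s/2}z$ gives
$$z''+\big(\lambda-\tfrac14+O(e^{-s/2})\big)z=0.$$
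For $\lambda>\frac14$ there are $\pi^{-1}\sqrt{\lambda-1/4}\,\ln T+O(1)$ zeros. For $\lambda\le\frac14$ there are $O(1)$ zeros, by Bargmann's bound and $\int^\infty se^{-s/2}\,ds<\infty$. This proves (c). ∎

## 7. Consequences and examples

### Proof of Corollary 2

(i) All $k_\alpha$ equal $3$, so case (c) applies with an empty sum.

Suppose that $h_p+\varepsilon\Delta\ge0$ and $h_p$ is critical. The logarithmic cutoffs $v_n$ from Lemma 4 satisfy $\varepsilon\|\nabla(f_pv_n)\|^2\le h_p[f_pv_n]\to0$. Then $f_p$ is constant and $V_p=0$. This proves the second sentence.

(ii) All $s_p$ are equal, and $\mathcal R$ is either empty or contains all four triples. Unless both pairs and triples are critical, case (c) applies with an empty sum.

If both are critical, case (a) applies. Then $\Gamma_{\alpha\beta}=9/8$ for $\alpha\ne\beta$, and the only positive eigenvalue of $\Gamma$ is $27/8$, with eigenvector $(1,1,1,1)$. Hence
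$$N(E)=\frac1\pi\sqrt{\frac{27L}2}+O(L^{1/4}).$$
By uniqueness of $f_p$ and $\varphi_\alpha$, the function $Su$ is permutation symmetric when all $u_\alpha$ are equal. These trial functions give the same lower bound on the bosonic subspace. Inverting the asymptotics gives the claim. ∎

### Proof of Theorem 3

Take equal masses. We use an attractive pocket with an outer barrier, the shape known in physics to give Borromean binding in the plane [11, 12].

Fix radial $\phi,B\in C_c^\infty(\mathbb R^2)$ such that:

- $\phi$ is supported in $|\xi|<1$ and equals $-|\xi|^2/2$ near $0$;
- $B\ge0$ is nonzero and supported in $1<|\xi|<2$.

Put $V^\lambda=\lambda\Delta\phi+\lambda^2|\nabla\phi|^2$. This potential has the zero-energy solution $e^{\lambda\phi}$, so it is critical. For $\varepsilon>0$ the potential $V^\lambda+\varepsilon B$ is subcritical. Its solution is $e^{\lambda\phi}$ times the radial solution for $\varepsilon B$, which is constant on the unit disc.

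Consider triples with such pair potentials, varying the $\lambda$'s and keeping the $\varepsilon$'s fixed. We need two facts.

*Fact 1. Along a continuous path starting at a subcritical triple, the infimum of the parameters where nonnegativity fails gives a critical triple.*

A small change of the $\lambda$'s multiplies $J_\alpha$ by $1+o(1)$ and changes $U_\alpha$ by $o(1)\omega_\alpha$. By Proposition 6 and Lemma 5(i), subcriticality is therefore an open condition. Nonnegativity is a closed condition, and the fact follows.

*Fact 2. If $n\in\{2,3\}$ pairs interact through $V^\lambda$ and any remaining pair does not interact, the triple has negative spectrum for large $\lambda$.*

Near $y=0$ the operator is the oscillator $-\Delta+\lambda^2\sum|x_p|^2-2n\lambda$. The form $\sum|x_p|^2$ has double eigenvalues $\mu_1,\mu_2$. They equal $\frac12,\frac32$ for $n=2$, and $\frac32,\frac32$ for $n=3$. The ground state energy $2\lambda(\sqrt{\mu_1}+\sqrt{\mu_2}-n)$ is negative in both cases. Cutting off the Gaussian ground state at a fixed radius costs an exponentially small error.

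Let $\lambda_2,\lambda_3>0$ be the resulting thresholds for the paths starting at $\lambda=0$.

**Case (a).** Take $V_p=V^{\lambda_3}$ for all pairs. All pairs and all triples are critical.

**Case (b).** Take
$$V_{13}=0,\quad V_{14}=V_{34}=V^{\lambda_2},\quad V_{24}=B,\quad V_{23}=V^\lambda,\quad V_{12}=V^\lambda+\varepsilon B.$$
Then $134\in\mathcal R_0$. At $\lambda=\lambda_2$ and $\varepsilon=0$, the operators $h_{124}$ and $h_{234}$ are at least $B(x_{24})$. They therefore remain subcritical for $\lambda$ near $\lambda_2$ and all $\varepsilon\ge0$.

Choose such a value $\lambda'>\lambda_2$ at which $h_{123}$ has negative spectrum for $\varepsilon=0$. Fix $\varepsilon>0$ so small that this persists. At $\lambda=\lambda_2$ the operator $h_{123}$ is subcritical. By Fact 1 it is critical at some $\lambda\in(\lambda_2,\lambda')$. There $\mathcal R_0=\{134\}$ and $\mathcal R_1=\{123\}$.

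**Case (c).** Let $V_{12}=B$, and let the other pair potentials vanish. Increase the strength of an attractive $V_{123}\in C_c^\infty$ until $h_{123}$ becomes critical. Its solution $\varphi$ is smooth and lies in $L^2$.

Let $\tilde\varphi$ be any smooth positive function equal to $\varphi$ outside a compact set. Replace $V_{123}$ by $\Delta\tilde\varphi/\tilde\varphi-B(x_{12})\in C_c^\infty$. The new operator is nonnegative and has the null vector $\tilde\varphi/J_{123}\in\mathcal D$. So it is critical, with normalized solution $\tilde\varphi$. The norm $\|\tilde\varphi\|$ can be given any positive value.

Define $V_{124}$ by exchanging particles $3$ and $4$, and let all remaining potentials vanish. Then $\mathcal R=\mathcal R_1=\{123,124\}$. The matrix in (c) has eigenvalues $\pm9\pi^2/(2\|\tilde\varphi\|^2)$. The discrete spectrum is thus infinite exactly when $\|\tilde\varphi\|^2<18\pi^2$. ∎
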